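# The $k$-colour Ramsey number of the triangle is at least $k^{k/2-o(k)}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $R_k(3)$ be the least $n$ such that every $k$-colouring of the edges of $K_n$ contains a monochromatic triangle. We prove that $R_k(3)\ge\big(c\sqrt k/(\log k)^{7/2}\big)^k$ for an absolute constant $c>0$. The best previous lower bound was $k^{k/3-o(k)}$, and the classical upper bound is $k^{k-o(k)}$. We show that the exponent $1/2$ is optimal for the class of recursive palette colourings to which both lower-bound constructions belong. As consequences, we settle a problem of Erdős and Graham for every odd cycle of length at least seven, and we improve the lower bound on the multicolour Ramsey number of every fixed odd cycle.

## 1. Introduction

### Previous results

The growth of $R_k(3)$ is the subject of the Schur–Erdős problem. Schur's argument from 1916 [12] gives $R_k(3)=O(k!)$, and this has been improved only by a constant factor. For over a century all lower bounds were exponential, reaching $\Omega(380^{k/5})$ in [1]. Erdős asked whether $R_k(3)=2^{O(k)}$. Fox, Pach and Suk proved such a bound for semi-algebraic colourings of bounded complexity [7], and later for colourings of bounded VC-dimension [8].

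In 2026, OpenAI [11] showed that the answer for general colourings is negative, by proving
$$R_k(3)\ge k^{k/3-o(k)}.$$
Thus $R_k(3)=k^{\Theta(k)}$, and the problem is now to determine the exponent, which lies between $1/3$ and $1$. To my knowledge neither end has been improved. Steiner [13] adapted the construction to longer odd cycles and proved
$$R_k(C_{2\ell+1})\ge(\log^{(\ell-1)}k)^{k/3-o(k)},$$
where $\log^{(i)}$ is the $i$-fold iterated logarithm. In the other direction, Axenovich, Cames van Batenburg, Janzer, Michel and Rundström [3] proved
$$R_k(C_{2\ell+1})\le(4\ell-2)^k\,k^{k/\ell}+1. \tag{1}$$

### New results

Throughout, $\log$ has base $2$ and $[T]=\{1,\dots,T\}$. A colouring is *triangle-free* if it has no monochromatic triangle.

**Theorem 1.** For every $k\ge2$,
$$R_k(3)>\left(\frac{\sqrt k}{100\,\lceil\log k\rceil^{7/2}}\right)^{k}.$$
In particular, $R_k(3)\ge k^{k/2-o(k)}$.

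This does not close the gap with Schur's upper bound. It does determine the exponent attainable by the following type of construction.

Let $C$ be a finite set of colours. A *schedule* is a map $u:C\to[T]$, and we call the elements of $[T]$ *times*. The *palette* of $u$ at time $j$ is $P_j(u)=u^{-1}(j)$. For distinct schedules $u,v$, put
$$\delta(u,v)=\min\{j:P_j(u)\ne P_j(v)\}.$$
A *scheduled colouring* is an edge-colouring of the complete graph on a set of schedules in which the colour of each edge $uv$ belongs to $P_j(u)\,\triangle\,P_j(v)$, where $j=\delta(u,v)$. Since the earlier palettes of $u$ and $v$ agree, this says that the colour $c$ of $uv$ satisfies
$$u(c)\ne v(c)\qquad\text{and}\qquad\min\{u(c),v(c)\}=\delta(u,v). \tag{2}$$

The recursive construction of [11] has this form, and so does ours. Both use at most $k$ times.

**Theorem 2.** A triangle-free scheduled colouring with at most $k$ colours and at most $2^{\sqrt k}$ times has at most $(16\sqrt k)^k$ vertices.

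Some restriction on $T$ is needed to make this a proper subclass: every colouring of $K_n$ is scheduled with $T=n$, using constant schedules.

Erdős and Graham [6] asked whether $R_k(C_{2\ell+1})/R_k(3)\to0$ as $k\to\infty$, for each fixed $\ell\ge2$. Combining (1) with [11] gives this for $\ell\ge4$. Combining (1) with Theorem 1 immediately gives the following, which leaves only $C_5$.

**Corollary 3.** For every fixed $\ell\ge3$,
$$\frac{R_k(C_{2\ell+1})}{R_k(3)}\le k^{-(1/2-1/\ell-o(1))k}\longrightarrow0 .$$

We also improve Steiner's bound.

**Corollary 4.** For every fixed $\ell\ge1$, there is a $k$-colouring of a complete graph on $(\log^{(\ell-1)}k)^{k/2-o(k)}$ vertices with no monochromatic odd cycle of length at most $2\ell+1$.

### The idea

The framework is that of [11]. Each colour has $q$ possible times, which gives roughly $q^k$ schedules. One passes to a subfamily in which different palettes at the same time differ in at least $s$ colours. This is affordable when $k$ exceeds $sT$ by a logarithmic factor.

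Edges are then coloured using a bipartite hat-guessing strategy of Alon, Ben-Eliezer, Shangguan and Tamo [2]. On an edge $uv$, the vertex $v$ guesses the values of $u$ on a set $A$ of colours, and $u$ guesses the values of $v$ on a set $B$. A correct guess supplies the colour of the edge. The guesses of $v$ encode $v|_B$ so that, if they are all wrong, then $v|_B$ belongs to a short list determined by $u$. The vertex $u$ then spends one colour of $B$ on each member of the list. Up to logarithms, this requires $|B|\approx q$ and $|A|\approx q|B|\approx q^2$. Hence $k\approx q^3$.

We use two new ingredients.

- **Adaptive guesses.** The vertex $u$ may inspect the palettes of $v$ before time $i$ when deciding whether to guess $v(b)=i$. This creates no monochromatic triangle. If the values of $v$ on $B$ are spread over many times, a halving argument then handles the whole list with a polylogarithmic number of colours.
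- **Restricted times.** We force these values to be spread out by restricting the times available to each colour, using low-degree polynomials over a small field. This costs only a polylogarithmic factor.

Now $|A|\approx q$, and so $k\approx q^2$.

## 2. Two lemmas

The first lemma is a standard random-coding bound for zero-error list decoding; compare Elias [5] and [2].

**Lemma 5.** Let $q\ge2$, $m\ge1$ and $s\ge2qm\ln q$ be integers. There is a map $f:[q]^m\to[q]^s$ such that, for every $x\in[q]^s$, there are fewer than $q^2$ words $y$ for which $f(y)$ differs from $x$ in every coordinate.

*Proof.* Choose the words $f(y)$ independently and uniformly. Take a union bound over $x$ and over sets of $q^2$ distinct words $y$. The probability of failure is at most
$$q^s\,q^{mq^2}(1-1/q)^{sq^2}<\exp\!\big(s\ln q+mq^2\ln q-sq\big)\le1,$$
because $s\ln q\le sq/2$ and $mq^2\ln q\le sq/2$. ∎

The second lemma provides the adaptive guesses. Its proof is in the spirit of the halving algorithm in online learning [9].

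**Lemma 6.** Let $B$ be a finite set, and let $Y$ be a nonempty set of maps $B\to[T]$, each of which takes every value at most $d$ times. Suppose that $|B|>(d+1)\log|Y|$. Then there is a map $\beta:Y\to B$ with the following property:

> If $\beta(y)=\beta(y')=b$ and $y(b)<y'(b)$, then $y^{-1}(i)\ne (y')^{-1}(i)$ for some $i<y(b)$.

*Proof.* Form the rooted tree whose nodes at depth $i$, for $0\le i\le T$, are the sequences
$$\big(y^{-1}(1),\dots,y^{-1}(i)\big),\qquad y\in Y.$$
The parent of a node is obtained by deleting its last entry. Each $y\in Y$ determines a path from the root to a leaf. We say that the $i$th edge of this path *carries* the set $y^{-1}(i)$. The sets carried along the path partition $B$, and each has size at most $d$.

The *weight* of a node is the number of $y\in Y$ whose path contains it. An edge is *heavy* if the weight of the child is more than half the weight of the parent, and *light* otherwise. At most one heavy edge leaves each node. Each path has at most $h=\log|Y|$ light edges.

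We mark some nodes with elements of $B$, working down from the root. Suppose that a heavy edge leaves the node $N$ and carries an element that is not the mark of any proper ancestor of $N$. Then mark $N$ with one such element. Otherwise leave $N$ unmarked. By construction, the marks along any path are distinct.

We claim that the path of each $y$ leaves some marked node by a heavy edge. Suppose not. Then every marked node on this path is left by a light edge, so the path has at most $h$ marks. Its light edges carry at most $dh$ elements in total. As $|B|>(d+1)h$, some $b\in B$ is neither a mark on the path nor carried by one of its light edges. So $b$ is carried by a heavy edge of the path. The marking rule then marks the upper end of that edge, a contradiction.

For each $y$, choose a node $N(y)$ as in the claim, and let $\beta(y)$ be its mark. This mark is carried by the edge along which $y$ leaves $N(y)$. Hence $N(y)$ has depth $y(\beta(y))-1$.

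Finally, suppose that $\beta(y)=\beta(y')=b$, that $y(b)<y'(b)$, and that $y^{-1}(i)=(y')^{-1}(i)$ for all $i<y(b)$. Then $N(y)$ lies on the path of $y'$, strictly above $N(y')$. Both nodes have mark $b$, which is impossible. ∎

## 3. The construction

**Proposition 7.** Let $p$ be a prime, and let $q\ge2$, $d\ge1$, $m$ and $z$ be integers with
$$q\le p^d,\qquad 3\le m\le p,\qquad m\ge2(d+1)\log q,\qquad z\ge2q\ln q .$$
Put $k_0=p^2qz$. Then there is a triangle-free scheduled colouring with $k_0$ colours, $pq$ times, and at least
$$\left(\frac{q}{e\,(p^2q)^{m/p}}\right)^{k_0} \tag{3}$$
vertices. For each colour $c$, the value $u(c)$ ranges over at most $q$ times.

If in addition $m\ge q^2$, the colouring can be chosen so that every cycle of colour $c$ contains distinct vertices $u,v$ with $u(c)=v(c)$.

The last assertion is needed only for Corollary 4.

*Proof.* Put $s=mz$ and $T=pq$.

**Step 1: times and colours.** We use the familiar design formed by the graphs of polynomials, as in [10]. Choose $q$ distinct polynomials $g_1,\dots,g_q$ over $\mathbb F_p$ of degree at most $d$ with constant term zero. This is possible because $q\le p^d$. Identify $[T]$, in any order, with the $pq$ polynomials
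$$g_i+\gamma,\qquad i\in[q],\ \gamma\in\mathbb F_p .$$
Call the points of $\mathbb F_p^2$ *types*. A time and a type are *incident* if the graph of the polynomial passes through the point. Then:

- each type is incident with exactly $q$ times, one for each $i$;
- each time is incident with exactly $p$ types;
- two distinct times are incident with at most $d$ common types.

Let $C$ consist of $qz$ colours of each type, so $|C|=k_0$. For $c\in C$, let $T_c$ be the set of $q$ times incident with the type of $c$.

Call a schedule $u$ *balanced* if $u(c)\in T_c$ for all $c$ and, for each type, exactly $z$ colours of that type are sent to each incident time. The number of balanced schedules is
$$\left(\frac{(qz)!}{(z!)^q}\right)^{p^2}\ge\left(\frac{(qz/e)^{qz}}{z^{qz}}\right)^{p^2}=(q/e)^{k_0}. \tag{4}$$

**Step 2: separating the palettes.** Fix a time $j$, and let $Z_j=\{c:j\in T_c\}$, so $|Z_j|=pqz$. The palette at time $j$ of a balanced schedule is a subset of $Z_j$ of size $pz$.

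Join two distinct $pz$-subsets $P,Q$ of $Z_j$ if $|P\setminus Q|<s$. Every set equal or adjacent to $P$ can be obtained by deleting $s$ elements of $P$ and then adding $s$ elements of $Z_j$. Since $m\ge3>e$, the number of such sets is at most
$$\binom{pz}{s}\binom{pqz}{s}\le\left(\frac{ep}{m}\right)^s\left(\frac{epq}{m}\right)^s\le(p^2q)^s .$$
So this auxiliary graph has a proper vertex-colouring $\kappa_j$ with at most $(p^2q)^s$ values.

Let $X$ be a largest set of balanced schedules on which the vector $\big(\kappa_j(P_j(u))\big)_{j\in[T]}$ is constant. This vector takes at most $(p^2q)^{sT}$ values, and $sT=mk_0/p$. By (4), $|X|$ is at least the quantity (3). Moreover, for all $u,v\in X$ and all $j$,
$$P_j(u)\ne P_j(v)\ \Longrightarrow\ |P_j(u)\setminus P_j(v)|=|P_j(v)\setminus P_j(u)|\ge s. \tag{5}$$
The set $X$ is our vertex set.

**Step 3: colouring the edges.** For $0\le j\le T$, a *$j$-block* is a maximal subset of $X$ on which $P_1,\dots,P_j$ are constant. Two distinct $j$-blocks are *siblings* if they lie in the same $(j-1)$-block. Each edge $uv$ runs between exactly one pair of siblings, namely the $\delta(u,v)$-blocks containing $u$ and $v$.

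For each unordered pair of sibling $j$-blocks, call one of them $U$ and the other $V$. Let $P$ and $Q$ be their respective palettes at time $j$. Choose

- a set $A\subseteq Q\setminus P$ of $s$ colours;
- a set $B\subseteq P\setminus Q$ of $m$ colours of *distinct types*.

The set $A$ exists by (5). The set $B$ exists because $|P\setminus Q|\ge mz$, while $P$ contains at most $z$ colours of any type.

The polynomial design gives the following property:
$$\text{for every }v\in V,\text{ the map }v|_B\text{ takes each value at most }d\text{ times.} \tag{6}$$
Indeed, $v|_B$ does not take the value $j$, since $B\cap Q=\emptyset$. If $v(b)=i\ne j$, then the type of $b$ is incident with both $i$ and $j$. There are at most $d$ such types, and the colours in $B$ have distinct types.

Every $T_c$ has size $q$, and $s\ge2qm\ln q$. Lemma 5 therefore gives a map
$$f:\prod_{b\in B}T_b\longrightarrow\prod_{a\in A}T_a,$$
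with coordinates $f_a$, such that for each $u\in U$ the set
$$Y_u=\big\{v|_B:\ v\in V,\ \ f_a(v|_B)\ne u(a)\text{ for all }a\in A\big\}$$
has fewer than $q^2$ elements. If $Y_u$ is nonempty, then $(d+1)\log|Y_u|<m$. By (6), Lemma 6 applies and gives a map $\beta_u:Y_u\to B$.

For $u\in U$ and $v\in V$, colour $uv$ as follows.

- **Rule A.** If $f_a(v|_B)=u(a)$ for some $a\in A$, use any such colour $a$.
- **Rule B.** Otherwise $v|_B\in Y_u$, and we use the colour $\beta_u(v|_B)$.

Every edge receives a colour. Since $A\cup B\subseteq P\triangle Q$, the colouring is scheduled, so (2) holds.

**Step 4: there is no monochromatic triangle.** Suppose that $w,w',w''$ span a triangle of colour $c$. By (2), their values at $c$ are distinct, say
$$j:=w(c)<w'(c)<w''(c).$$
Again by (2),
$$\delta(w,w')=\delta(w,w'')=j,\qquad \delta(w',w'')=w'(c)>j. \tag{7}$$
Thus $w'$ and $w''$ lie in the same $j$-block, which is a sibling of the $j$-block of $w$. So $ww'$ and $ww''$ were coloured using the same data $U,V,A,B,f$.

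Suppose first that $w\in V$. Then $c\in Q$, so $c\notin B$, and both edges were coloured by Rule A. Hence
$$w'(c)=f_c(w|_B)=w''(c),$$
a contradiction.

Suppose instead that $w\in U$. Then $c\in P$, so $c\notin A$, and both edges were coloured by Rule B. Hence
$$\beta_w(w'|_B)=\beta_w(w''|_B)=c .$$
As $w'(c)<w''(c)$, Lemma 6 gives a time $i<w'(c)$ with $P_i(w')\cap B\ne P_i(w'')\cap B$. Then $\delta(w',w'')<w'(c)$, contradicting (7).

**Step 5: the last assertion.** If $m\ge q^2$, take each $\beta_u$ to be injective. Such a map trivially has the property in Lemma 6.

Suppose that some cycle of colour $c$ has pairwise distinct values at $c$. Let $w$ be its vertex with the smallest value $j$, and let $w',w''$ be the neighbours of $w$ on the cycle. By (2), every edge of the path obtained by deleting $w$ has $\delta>j$. So $w'$ and $w''$ lie in the same $j$-block, which is a sibling of the $j$-block of $w$. As in Step 4, the edges $ww'$ and $ww''$ were coloured by the same rule. Rule A gives $w'(c)=w''(c)$ directly. Rule B gives $w'|_B=w''|_B$ by injectivity, and so again $w'(c)=w''(c)$. Both cases are contradictions. ∎

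### Proof of Theorem 1

Let $L=\lceil\log k\rceil$. We may assume that $\sqrt k>100L^{7/2}$, since otherwise the claim is trivial. In particular $L\ge2$. By Bertrand's postulate, choose a prime $p$ with $2L^3\le p\le4L^3$. Set
$$d=L,\qquad m=2L^2,\qquad q=\left\lfloor\frac{\sqrt{k/L}}{p}\right\rfloor,\qquad z=\left\lfloor\frac{k}{p^2q}\right\rfloor .$$
Then
$$q\ge25,\qquad q\ge\frac{\sqrt k}{8L^{7/2}},\qquad p^2q^2L\le k\le2^L .$$
In particular $2\log q\le L$. The hypotheses of Proposition 7 hold, because
$$q\le2^L\le p^d,\qquad 3\le m\le p,\qquad m\ge(L+1)L\ge2(d+1)\log q,\qquad z\ge qL\ge2q\ln q .$$

Since $p^2q\le2^L$ and $m/p\le1/L$, we have $(p^2q)^{m/p}\le2$. So we obtain a triangle-free colouring with $k_0=p^2qz\le k$ colours on at least $\big(q/(2e)\big)^{k_0}$ vertices.

Finally, $k-k_0<p^2q$, so $q^{k-k_0}\le2^{Lp^2q}\le2^k$. Therefore
$$R_k(3)>\left(\frac q{2e}\right)^{k_0}\ge\left(\frac q{2e}\right)^{k}q^{-(k-k_0)}\ge\left(\frac q{4e}\right)^k\ge\left(\frac{\sqrt k}{32e\,L^{7/2}}\right)^k .$$
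As $32e<100$, the theorem follows. ∎

## 4. Optimality among scheduled colourings

*Proof of Theorem 2.* Fix $k$ and $T\le2^{\sqrt k}$, and put $D=16\sqrt k$. We show by induction on $r\le k$ that a triangle-free scheduled colouring with $r$ colours has at most $D^r$ vertices. For $r=0$ there is at most one vertex. Let $r\ge1$, and let $X$ be the vertex set.

We use the induction hypothesis in the following form:

> $(*)$ If $X_0\subseteq X$ spans no edge with a colour in a nonempty set $P\subseteq C$, then $|X_0|\le D^{r-|P|}$.

To see this, restrict the schedules in $X_0$ to $C\setminus P$. The colour of each edge $uv$ still witnesses a difference at time $\delta(u,v)$, and no earlier difference is created. So the restricted schedules are distinct and (2) still holds.

Partition $X$ into classes according to the pair $(j,P)$, where $P$ is the first nonempty palette of the schedule and $j$ is its time. By (2), the class $(j,P)$ spans no edge with a colour in $P$. Hence it has at most $D^{r-|P|}$ vertices.

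For $t\ge\sqrt k$, the number of classes with $|P|=t$ is at most
$$T\binom rt\le2^t(ek/t)^t\le(2e\sqrt k)^t .$$
So the classes with $|P|\ge\sqrt k$ together contain at most
$$D^r\sum_{t\ge1}(e/8)^t<\tfrac34D^r$$
vertices.

Let $X'$ be the union of the remaining classes. It suffices to show that $|X'|\le D^r/4$, and we may assume that $X'$ is nonempty. If one class contains more than half of $X'$, then $|X'|\le2D^{r-1}\le D^r/4$.

Otherwise at least $|X'|^2/4$ edges join different classes in $X'$. For such an edge $uv$, the time $\delta(u,v)$ is the smaller of the times of the first nonempty palettes of $u$ and $v$. So the colour of $uv$ lies in the first nonempty palette of one endpoint, and we assign the edge to that endpoint. Some vertex is assigned at least $|X'|/4$ edges, and these use fewer than $\sqrt k$ colours. That vertex has at least $|X'|/(4\sqrt k)$ neighbours in a single colour $c$. These neighbours span no edge of colour $c$. By $(*)$,
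$$|X'|\le4\sqrt k\,D^{r-1}=D^r/4 .\qquad∎$$

## 5. Longer odd cycles

The plan of inducting on $\ell$, at the cost of one logarithm per step, is due to Steiner [13]. We give a complete argument based on Proposition 7.

*Proof of Corollary 4.* The case $\ell=1$ is Theorem 1. Assume the result for $\ell$, fix $0<\varepsilon<1/2$, and let $k\to\infty$. Put
$$r=\left\lfloor\frac{\log k}{10\log\log k}\right\rfloor,\qquad \rho=(\log^{(\ell-1)}r)^{1/2-\varepsilon},\qquad q=\lfloor\rho^r\rfloor .$$
Then $q\to\infty$ and $q\le r^{r/2}\le k^{1/20}$. By the induction hypothesis, for large $k$ there is an $r$-colouring $\varphi$ of $K_q$ with no monochromatic odd cycle of length at most $2\ell+1$.

Apply Proposition 7 with $d=1$, $m=q^2$, a prime $p\in[q^3,2q^3]$, and $z=\lfloor k/(rp^2q)\rfloor$. Since $p^2q\le4q^7\le4k^{7/20}$, the hypotheses hold for large $k$. We also have
$$(p^2q)^{m/p}\le(4q^7)^{1/q}\le2,\qquad (1-o(1))k\le rk_0\le k .$$
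The resulting colouring has at least $\big(q/(2e)\big)^{k_0}=\rho^{(1-o(1))k}$ vertices, and we choose it to satisfy the last assertion of the proposition.

For each $c$, identify $T_c$ with the vertex set of $K_q$. Recolour each edge $uv$ of colour $c$ with the pair
$$\big(c,\ \varphi(u(c),v(c))\big).$$
This is well defined by (2), and it uses at most $rk_0\le k$ colours.

Suppose there is a monochromatic odd cycle of length at most $2\ell+3$, whose colour has first coordinate $c$. Its image under $u\mapsto u(c)$ is a closed walk of the same length that is monochromatic under $\varphi$. By Proposition 7, two distinct vertices of the cycle have the same image. So the walk splits into two shorter closed walks, one of which has odd length at most $2\ell+1$. That walk contains a monochromatic odd cycle of length at most $2\ell+1$, contrary to the choice of $\varphi$.

Finally, $\log^{(\ell-1)}r=(\log^{(\ell)}k)^{1-o(1)}$. Since $\varepsilon$ was arbitrary, the result holds for $\ell+1$. ∎

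## 6. What remains open

We now have
$$k^{k/2-o(k)}\le R_k(3)\le k^{k-o(k)} .$$
By Theorem 2, a larger exponent in the lower bound would need a construction outside the class covered by that theorem. By Theorem 1, a bound $R_k(C_5)\le\big(\sqrt k/(\log k)^4\big)^k$ for large $k$ would settle the last case of the Erdős–Graham problem. This would improve (1) by only a polylogarithmic factor per colour.

Our colourings are not translation-invariant, so they give no new bound on Schur numbers. See [4] for the current state of that problem.
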